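\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\E{\mathbb E}\def\K{\mathbb K}
\def\cA{\mathcal A}\def\cG{\mathcal G}\def\cN{\mathcal N}\def\cQ{\mathcal Q}
\def\cM{\mathcal M}\def\cD{\mathcal D}\def\cY{\mathcal Y}\def\fB{\mathfrak B}
\def\Wh{\operatorname{Wh}}\def\dist{\operatorname{dist}}\def\one{\mathbf 1}

\begin{document}
\title{The Farrell--Jones conjecture for Steinberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Xin Li's version of the Farrell--Jones conjecture for every ample Hausdorff groupoid $\cG$ with torsionfree isotropy. Thus the $K$-theory of the Steinberg algebra $\cA_k(\cG)$ over a regular Noetherian ring $k$, and its homotopy $K$-theory over any $k$, are assembled from the homology of $\cG$. We deduce discretization for torsionfree Hausdorff independent groupoids.
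\end{abstract}
\maketitle

\section{Introduction}

Let $\cG$ be an ample groupoid, $k$ a commutative unital ring and $\cA_k(\cG)$ the Steinberg algebra. Xin Li \cite{Li} attached to $\cG$ a connective spectrum $\K(\fB\cG)$ whose homology is the groupoid homology $H_*(\cG)$. Let $\E$ be either nonconnective $K$-theory or Weibel's homotopy $K$-theory $KH$. There is an assembly map
\begin{equation}\label{map:li}
\K(\fB\cG)\wedge \E(k)\longrightarrow \E(\cA_k(\cG)).
\end{equation}
Call $\cG$ \emph{torsionfree} if all its isotropy groups are. Li conjectured that \eqref{map:li} is an equivalence for $\E=K$ when $\cG$ is torsionfree and $k$ is regular Noetherian. Arnone, Corti\~nas and Mukherjee \cite{ACM} record the conjecture and give evidence for it from Exel--Pardo groupoids. Our main theorem proves it for all Hausdorff groupoids.

\begin{thm}\label{thm:main}
Let $\cG$ be a torsionfree ample Hausdorff groupoid.
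\begin{enumerate}[i)]
\item For $\E=KH$, the map \eqref{map:li} is an equivalence for every $k$.
\item For $\E=K$, it is an equivalence for every regular Noetherian $k$.
\end{enumerate}
\end{thm}

No countability, amenability or finiteness hypothesis is made on $\cG$. The next two theorems are consequences.

\begin{thm}\label{thm:low}
Let $\cG$ be as above and let $k$ be regular Noetherian.
\begin{enumerate}[i)]
\item The ring $\cA_k(\cG)$ is $K$-regular, and there is a spectral sequence $H_p(\cG,K_q(k))\Rightarrow K_{p+q}(\cA_k(\cG))$.
\item $K_n(\cA_k(\cG))=0$ for $n<0$, and $K_0(\cA_k(\cG))=H_0(\cG)\otimes K_0(k)$.
\item If $k$ is a field or $\Z$, there is an exact sequence
\[
H_2(\cG)\to H_0(\cG)\otimes k^\times\to K_1(\cA_k(\cG))\to H_1(\cG)\to 0.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:disc}
Let $\cG$ be an independent groupoid in the sense of \cite{CL}, such as the universal groupoid of an inverse semigroup, and let $\cG_d$ be its discretization. Assume that $\cG$ is Hausdorff and that both groupoids are torsionfree. Then $KH(\cA_k(\cG_d))\to KH(\cA_k(\cG))$ is an equivalence. The same holds for $K$ if $k$ is regular Noetherian.
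\end{thm}

For these groupoids, Theorem \ref{thm:disc} is the case of $KH$ in \cite[Conjecture 2]{ACM}. The closest earlier results concern special families: graph groupoids \cite{ABC}, Exel--Pardo groupoids \cite{ACM}, and the groupoids of self-similar actions on higher rank graphs and of Artin inverse semigroups \cite{CL}. For a group, part ii) of Theorem \ref{thm:main} is the torsionfree $K$-theoretic Farrell--Jones conjecture, proved for hyperbolic groups in \cite{BLR}. The coarse analogue was proved under finite decomposition complexity in \cite{RTY}. Results about groups do not apply directly to a general ample groupoid, which need not come from a partial group action \cite{BK}. We do not treat non-Hausdorff groupoids, nor groupoids with torsion.

The proof follows the strategy of transfers and flows of Farrell and Jones \cite{FJ} and of \cite{BLR}. The space of all paths of bounded speed takes the place of the geodesic flow. The task is to mark paths so that a stretch of length $n$ sees only $o(n)$ marks. A first gain comes from averaging distance functions along paths and counting paths. That idea is taken from OpenAI's proof of the Bass trace conjecture \cite{OAI}.

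For a general groupoid this gain is not enough, because the marks must depend continuously on the unit. The number of isomorphism types of balls of radius $n$ can be doubly exponential, which defeats a union bound. The Lov\'asz local lemma does not help, as it has no continuous or even Borel version on general graphs of exponential growth (see \cite{BY}). The main new step, Lemma \ref{lem:boost}, removes this obstacle. It turns a covering estimate at one scale into an estimate with nearly the same exponent at an exponentially smaller scale. After three applications the number of types is negligible.

Several other known ideas are used. Lemma \ref{lem:first} uses Maurey's empirical method. Lemma \ref{lem:boost} combines the free energy of deterministic annealing \cite{Ro} with the covering argument of Douady and Oesterl\'e \cite{DO}. The marks are chosen by exponential random shifts as in \cite{MPX}, and Lemma \ref{lem:period} is an approximate form of the theorem of Fine and Wilf \cite{FW}. The reduction to a vanishing theorem is in the spirit of \cite{CE}.

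Section \ref{sec:prelim} reduces Theorem \ref{thm:main} to the vanishing Theorem \ref{thm:vanish}. Section \ref{sec:squeeze} proves a squeezing theorem whose loss is linear in the number of marks. Section \ref{sec:thin} contains the covering estimates, and Section \ref{sec:marks} constructs the marks. The proofs are completed in Section \ref{sec:transfer}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\cG$ is a torsionfree ample Hausdorff groupoid with unit space $X$. Unadorned tensor products are over $\Z$.

\subsection{Vertices and types}
The elements of a fiber $V_x=r^{-1}(x)$ are called \emph{vertices}. The groupoid acts on the fibers on the left. A bisection $U$ acts on each fiber on the right, by a partial bijection $o\mapsto oU$. Let $\langle U\rangle$ be the subgroupoid generated by $U$ and $X$. The \emph{$U$-class} of $o$ is $o\langle U\rangle$.

Vertices extend to nearby fibers, and distinct vertices stay distinct because $\cG$ is Hausdorff. A construction in the fibers is \emph{local} if it commutes with the left action and is locally constant in $x$.

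Suppose $X$ is compact. Let $S\ni X$ be a symmetric family of $\Delta\ge2$ compact open bisections. Let $d(o,o')$ be the least length of a word $W$ in $S$ with $oW=o'$. A ball $B(o,R)$ has at most $\Delta^R$ elements. The \emph{$R$-type} of $o$ is the set of pairs of words of length $R$ that are defined and equal at $o$. It is local and takes at most $2^{\Delta^{2R}}$ values. Balls of radius $R$ whose centers have the same $R$-type are canonically in bijection.

\subsection{Assembly}
A \emph{$\cG$-ring} is an equivariant sheaf $A$ of dg rings with local units on $X$. For $W\to X$ \'etale, $A(W)$ denotes the compactly supported sections over $W$. The crossed product $A\rtimes\cG$ is $A(\cG)$ with convolution. For ordinary (that is, not dg) $A$, direct images along the bar resolution $\cG^{(\bullet+1)}\to X$ give a map
\begin{equation}\label{map:ass}
\big|[n]\mapsto \E(A(\cG^{(n)}))\big|\longrightarrow\E(A\rtimes\cG).
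\end{equation}
Let $\Wh(\cG;A)$ be its cofiber. The source has a spectral sequence with $E^2_{pq}=H_p(\cG,\E_q(A))$, where $\E_q(A)$ is the sheaf with stalks $\E_q(A_x)$.

For $A=k$ this is \eqref{map:li}. Indeed, the proof of Li's homology theorem \cite{Li} shows that $|\K(\fB\cG^{(\bullet)})|\to\K(\fB\cG)$ is an equivalence, and \eqref{map:li} is an equivalence for spaces.

We use three formal properties.
\begin{enumerate}[(W1)]
\item $\Wh$ sends extensions of $\cG$-rings to cofiber sequences. It commutes with filtered colimits of $\cG$-rings and with directed unions of open subgroupoids.
\item $\Wh$ is invariant under equivalence of groupoids, and under passage to the corner of an invariant idempotent that is full in each stalk.
\item Let $U$ be a compact open bisection. Let $\cQ_U$ be the $\cG$-ring whose stalk consists of the finite integer matrices on $V_x$ supported on pairs in the same $U$-class. Then $\Wh(\cG;A\otimes\cQ_U)\simeq\Wh(\langle U\rangle;A)$.
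\end{enumerate}
On the target of \eqref{map:ass} these are excision for rings with local units, continuity and Morita invariance. For (W3), note that $A\rtimes\langle U\rangle$ is a full corner of $(A\otimes\cQ_U)\rtimes\cG$. On the source they follow from the same facts, together with Morita invariance and Shapiro's lemma for groupoid homology \cite{CM}. By (W1) we assume from now on that $X$ is compact.

Put $\cQ=\bigoplus_U\cQ_U$, where $U$ runs over all compact open bisections.

\begin{lem}\label{lem:cyclic}
Under the hypothesis of either part of Theorem \ref{thm:main}, $\Wh(\langle U\rangle;k\otimes\cQ^{\otimes b})=0$ for all $b\ge0$.
\end{lem}
\begin{proof}
The units at which $U^{n!}$ is a unit form a compact open $\langle U\rangle$-invariant set $X_n$. Over it, $\langle U\rangle$ is compact and torsionfree, hence equivalent to a space. By (W1) we may therefore restrict to $X\setminus\bigcup X_n$. There $\langle U\rangle$ is the groupoid of a partial action of $\Z$ with clopen domains, whose enveloping space is Hausdorff. By (W2), the assembly map becomes $\E(R)_{h\Z}\to\E(R\rtimes\Z)$. Here $R=k\otimes R_0$, and $R_0$ is a directed union of finite products of matrix rings over $\Z$.

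For $KH$ this map is always an equivalence \cite{CT}. For $K$ its cofiber consists of twisted Nil terms. The unitalization of $R$ over $k$ and its Laurent extensions are directed unions of regular Noetherian rings along flat maps. So they are regular coherent, and the Nil terms vanish \cite{Wa}.
\end{proof}

\subsection{Reduction to a vanishing theorem}
Let $\Gamma$ be Karoubi's cone ring and $\Sigma=\Gamma/M_\infty$. Let $\cM\supset\cQ$ be the $\cG$-ring of all finite integer matrices indexed by the pairs $(o,U)$ and one more symbol $*$. Put
\[
\cN=\cM\otimes M_\infty+\cQ\otimes\Gamma,\qquad e=\epsilon_{**}\otimes\epsilon_{00},\qquad \cN^{\infty}=\operatorname{colim}_m\cN^{\otimes m},
\]
where the colimit is along $a\mapsto a\otimes e$. Call $A$ \emph{acyclic} if $K(A_x\otimes\Lambda)=0$ for all $x$ and every flat dg ring $\Lambda$ with local units. In each stalk, $e$ is equivalent to an idempotent in a copy of $\Gamma$. Hence $A\otimes\cN^\infty$ is acyclic for every $A$.

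\begin{thm}\label{thm:vanish}
$K((A\otimes\cN^\infty)\rtimes\cG)=0$ for every $\cG$-ring $A$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:vanish}]
We have $\cN/(\cM\otimes M_\infty)=\cQ\otimes\Sigma$. So the cofiber of $\Wh(\cG;A)\to\Wh(\cG;A\otimes\cN)$ is the suspension of $\Wh(\cG;A\otimes\cQ)$. By (W3), Lemma \ref{lem:cyclic} and induction on $a$, we get $\Wh(\cG;k\otimes\cQ^{\otimes b}\otimes\cN^{\otimes a})=0$ for $b\ge1$. Therefore $\Wh(\cG;k)\simeq\Wh(\cG;k\otimes\cN^\infty)$.

For the latter coefficients the source of \eqref{map:ass} vanishes by acyclicity, and the target vanishes by Theorem \ref{thm:vanish}. For $KH$, apply these two facts to all polynomial rings over $k$.
\end{proof}

\subsection{Torsion}
Let $A$ be acyclic and $B=A\rtimes\cG$. A \emph{filtered complex} is a dg $B$-module with a finite filtration whose layers are induced from given perfect dg $A(X)$-modules. Since $K(A(X))=0$, the filtration trivializes the image of the complex under the universal determinant functor \cite{MTW}. If the complex $C$ is contractible there is a second trivialization. Their difference is the \emph{torsion} $\tau(C)\in K_1(B)$. It is additive and natural in $A$.

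A \emph{based complex} is a finite sum of shifted modules $fB$, with $f\in A(X)$ idempotent, and a strictly triangular twisted differential $D$. We view it in the fibers. Each summand gives a \emph{cell} at each vertex, and $B$-linear maps become equivariant matrices over $A_x$ indexed by the cells. The \emph{entries} of $D$ are those of its twisting matrix. A local filtration by sets of cells makes it a filtered complex, provided that the entries within each layer join cells at the same vertex.

The axioms of a determinant functor give the following.
\begin{enumerate}[(T1)]
\item A filtered map that is induced on each layer by a quasi-isomorphism over $A(X)$ preserves $\tau$. In particular $\tau=0$ if the layers are contractible over $A(X)$.
\item The torsion of a based complex does not depend on the filtration by sets of cells. Indeed, two such filtrations are related by refining, merging, and exchanging consecutive layers with no entries between them.
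\item If $u$ is a self-equivalence of a based complex, then $\tau(\operatorname{cone}u)=\pm[u]$.
\end{enumerate}

\section{Squeezing with linear loss}\label{sec:squeeze}

Let $A$ be acyclic, and let $(C,D)$ be a based complex with a contraction $h$. Fix a local partial order on the cells such that the entries of $D$ strictly decrease it. Fix also a local graph of bounded degree on the cells, in which comparable cells are adjacent, as are the ends of each nonzero entry of $h$. In this section distances are taken in that graph.

\begin{thm}\label{thm:squeeze}
Let $U_1,\dots,U_m$ be compact open bisections and $N\ge1$. Suppose that each cell $y$ is locally assigned a color $j(y)\in\{1,\dots,m\}$ and a vertex $o(y)$. Assume that in every ball of radius $70N$,
\begin{enumerate}[i)]
\item at most $N$ colors occur, and
\item cells of the same color $j$ are assigned vertices in the same $U_j$-class.
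\end{enumerate}
Then $\tau(C)$ maps to zero in $K_1((A\otimes\cN^{\otimes m})\rtimes\cG)$.
\end{thm}
\begin{proof}
Put $r=10N$. Let $d_j(y)$ be the distance from $y$ to the set of cells of color $j$. Call $j$ \emph{active} at $y$ if $d_j(y)\le3r$, and \emph{far} at $y$ if $d_j(y)>5r$.

\smallskip\noindent Step 1: \emph{two conjugate differentials.}
Let $H^1$ and $H^0$ be copies of the module $\Gamma$ in degrees $1$ and $0$, and put $\one=\epsilon_{00}\Gamma$ in degree $0$. Their sum has two differentials: the identity $\theta:H^1\to H^0$, and an isomorphism $\theta':H^1\to H^0\oplus\one$. Let
\[
E=C\otimes(H^1\oplus H^0\oplus\one)^{\otimes m}.
\]
Its cells are the pairs $(y,J)$ with $J\in\{H^1,H^0,\one\}^m$. We say that an entry \emph{spends} $j$ if it changes $J_j$ from $H^1$ to something else.

Put $D_0=D+\sum_j\theta_j$. Let $\Xi$ act over $y$ as the sum of $\theta'_j-\theta_j$ over the colors active at $y$. With graded commutators, $\Xi^2=0$, $[D_0,\Xi]=[D,\Xi]$ and $[D_0,h]=1$. The operator $\Xi h$ is nilpotent, since it spends a color. Put $g=1+\Xi h$ and $D_1=gD_0g^{-1}$. We have $[D_0,g]=[D,\Xi]h-\Xi$, $\ \Xi g^{-1}=\Xi$ and $(\Xi h)^n=\Xi[h,\Xi]^{n-1}h$. Hence
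\begin{equation}\label{eq:D1}
D_1=D_0+\Xi-[D,\Xi]\Big(h+\sum_{n\ge1}(-1)^nh\,\Xi\,[h,\Xi]^{n-1}h\Big).
\end{equation}

\smallskip\noindent Step 2: \emph{truncation.}
A \emph{move} is an entry of $D_0$, an entry of $\Xi h$, or the reverse of an entry of $\theta_j$ at a cell where $j$ is far. We claim that a sequence of moves stays at distance less than $r$ from its starting point. At most $N$ colors are active somewhere in the ball of radius $r$, and none of them is far anywhere in it. So within the ball none is spent twice, and there are at most $N$ moves by $\Xi h$. Between those the cell $y$ only descends in the order. The displacement is thus at most $2N+1$, which proves the claim.

Delete from $E$ all cells that can be reached by moves from a cell $(y,J)$ with $J_j\ne\one$ and $d_j(y)>6r$ for some $j$. The deleted cells span a submodule stable under $D_0$ and $g^{\pm1}$. Let $E'$ be the quotient. Call $j$ \emph{idle} at $(y,J)$ if $j$ is far at $y$ and $J_j\neq\one$. By the claim, every deleted cell has an idle color. By construction, the set of deleted cells is stable under exchanging $H^1$ and $H^0$ in an idle coordinate.

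If $(y,J)$ survives and $J_j\ne\one$, choose locally a cell $y'$ of color $j$ within $6r$ of $y$, and label the $j$-th coordinate by $(o(y'),U_j)$. Label the coordinates equal to $\one$ by $*$. Tensor each entry of $D_0$, $D_1$ and $g^{\pm1}$ with the matrix units joining the labels at its ends. These entries join cells less than $r$ apart, so by ii) the result lies in $A\otimes\cN^{\otimes m}$. Thus $(E',D_0)$ and $(E',D_1)$ are based complexes over $(A\otimes\cN^{\otimes m})\rtimes\cG$.

In $(E',D_0)$ the cells with $J=(\one,\dots,\one)$ form a direct summand $C\otimes e^{\otimes m}$. Filter its complement by the height of $y$. For fixed $y$ and a fixed nonempty set $\{j:J_j\neq\one\}$, we obtain the cone of an identity. To see this, use an idle color if there is one; if there is none, nothing has been deleted. So $(E',D_0)$ is contractible, and its torsion is the image of $\tau(C)$.

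Now filter by the number of coordinates equal to $H^1$, and then by height. The isomorphism $g$ is the identity on layers. Hence $(E',D_1)$ has the same torsion.

\smallskip\noindent Step 3: \emph{cancellation.}
Partition the cells of $E'$ into \emph{blocks}. If $(y,J)$ has idle colors, its block is obtained by exchanging $H^1$ and $H^0$ in the idle coordinates. Otherwise its block consists of the three cells obtained by varying the coordinate $j(y)$. Each block is contractible under $\sum\theta_j+\Xi$.

Consider walks made of jumps within blocks and of entries of the terms of \eqref{eq:D1}. Call the terms containing commutators \emph{corrections}. A correction with $n\ge1$ commutators moves $y$ by at most $n+2\le3n$. Each commutator spends a color $j$ along an edge where $d_j$ passes between $3r$ and $3r+1$. If that edge lies in a ball of radius $r$, then $r\le d_j\le5r$ on the ball, so no jump in the ball restores $j$. Hence a walk uses at most $N$ commutators while it is within $r$ of its start. Its displacement is then at most $4N+3<r$, even in the middle of a correction. So it never leaves that ball.

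It follows that a closed walk contains no correction. It then contains no entry of $D$, so $y$ is constant along it. It can only spend colors that jumps can restore, so it stays in one block. Therefore walks define a partial order on the blocks, with chains of bounded length. Filter by the height in this order. The layers are sums of blocks, so the torsion is zero by (T1) and (T2).
\end{proof}

\section{Thin signals}\label{sec:thin}

In this section and the next, $S$ is fixed and $L$ is a sufficiently large integer. Constants in $O(\cdot)$ depend only on $\Delta$.

\subsection{Lines and signals}
A \emph{line of speed $n$} is a right-continuous step function $\gamma:\R\to V_x$ whose jumps $d(\gamma(u-),\gamma(u))$ add up to at most $n$ on each half-open interval of length $1$. Until Section \ref{sec:transfer}, all lines have speed $L$. Put
\[
\rho_t(o)=\int_t^{t+1}d(o,\gamma(u))\,du .
\]
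For a function $\zeta:I\to\ell^2(V_x)$, let $\|\zeta\|_I$ be its $L^2$ norm.

\begin{defi}
A \emph{signal of width $w$} assigns to each line $\gamma$ a measurable function $\xi:\R\to\ell^2(V_x)$, subject to the following conditions.
\begin{enumerate}[i)]
\item $\xi_u\ge0$, $\|\xi_u\|\le1$, and $\xi_u$ is supported in $B(\gamma(u),w)$.
\item The assignment commutes with time shifts.
\item $\xi|_{[0,1]}$ depends only on the restriction of $\gamma$ to a fixed bounded interval and on the type of a ball of fixed radius containing it. As an element of $L^2$, it is continuous in $\gamma$ for convergence in measure.
\end{enumerate}
\end{defi}

A \emph{chain} is a finite sequence of vertices $\pi_i$ with $d(\pi_i,\pi_{i+1})\le L$. Its \emph{$R$-pattern} lists the $R$-types of the $\pi_i$ and, for each $i$, the lexicographically first word of length $L$ leading from $\pi_i$ to $\pi_{i+1}$. The pattern of a line on an interval with integer ends is that of the chain $(\gamma(i))$.

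A function $y$ with $y_u$ supported in $B(\pi_{\lfloor u\rfloor},R)$ can be copied onto any chain with the same $R$-pattern. We call it a \emph{template} for that pattern, and we compare functions along different chains by such copying.

\begin{defi}
A signal is \emph{$(p,\delta,\ell,R)$-thin} if each $R$-pattern on $[0,\ell]$ has at most $\exp(p\ell\log\frac1\delta)$ \emph{coarse} and at most $\exp(p\ell\log^2\frac1\delta)$ \emph{fine} templates with the following property. On $[0,\ell]$, the signal of any line with that pattern is within $\delta$ of a coarse template and within $\delta^{20}$ of a fine one.
\end{defi}

\begin{lem}\label{lem:first}
There is a signal of width $4L$ with $\|\xi_u\|=1$ that is $(p,L^{-1/3},1,10L)$-thin for some $p=O(L/\log L)$.
\end{lem}
\begin{proof}
Let $\xi_t$ be the unit vector proportional to $(\Delta^{-2\rho_t}-\Delta^{-6L})_+$. Since $\rho_t(\gamma(t))\le L$, this is a signal of width $4L$. For $t\in[0,1]$ it is within $2\Delta^{-L}$ of the unit vector $\eta_t$ proportional to $\Delta^{-2\rho_t}$ on $B(\gamma(0),5L)$.

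Describe $\gamma$ on $[0,2]$ by a word of length at most $2L$ in $S$ and the times $t_i$ at which its letters are applied. Then
\[
\rho_t(o)=d(o,\gamma(0))+\sum_i c_{o,i}\,\phi(t+1-t_i),\qquad |c_{o,i}|\le1,
\]
where $\phi$ is truncation to $[0,1]$. The coefficients are determined by the word and the $10L$-type of $\gamma(0)$. Substituting other numbers $\tilde t_i$ for the $t_i$ gives a function $\tilde\rho$ and a template $\tilde\eta$. Rounding to multiples of $L^{-9}$ gives $\exp O(L\log L)$ fine templates.

For the coarse templates, round each $t_i$ up or down to a multiple of $1/L$. As the $t_i$ are nondecreasing, there are $\exp O(L)$ outcomes over all lines with the given pattern. Round at random, independently and without bias. Then $\tilde\rho_t(o)-\rho_t(o)$ is bounded by $2$ and has variance at most $2/L$. Its mean is at most $n_t/L$ in absolute value, where $n_t\le 2L$ counts the $t_i$ within $1/L$ of $t$ or $t+1$. Since $\int n_t\,dt\le8$, the expectation of
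\[
\int_0^1\sum_o\eta_t(o)^2(\tilde\rho_t(o)-\rho_t(o))^2\,dt
\]
is at most $18/L$. So some outcome satisfies $\|\tilde\eta-\eta\|_{[0,1]}=O(L^{-1/2})$.
\end{proof}

\subsection{Improving the scale}

\begin{lem}\label{lem:boost}
Let $\xi$ be a $(p,\delta,\ell,R)$-thin signal of width $w=O(L)$, with $R\ge w+L$ and $\|\xi\|_{[t,t+1]}\ge\frac12$ for all $t$. Put $T=\lceil\delta^{-1/8}\rceil$ and $\ell'=T\ell$. Assume that
\[
\delta\le L^{-1/3},\qquad \ell\le T,\qquad p\le L\le p\log\tfrac1\delta .
\]
Then there is a signal $\xi'$ of width $O(L)$ such that:
\begin{enumerate}[i)]
\item $\|\xi'-\xi\|_{[t,t+1]}\le\frac1{100}$ for all $t$;
\item each $(R+O(L))$-pattern on $[-\ell',2\ell']$ has $\exp O(pT\ell')$ templates such that, for every line with that pattern, $\xi'$ is within $2^{-T}$ of one of them on $[0,\ell']$.
\end{enumerate}
\end{lem}
\begin{proof}
Step 1: \emph{construction.}
By projecting onto a convex set, we may assume that each coarse template has $y_u\ge0$, $\|y_u\|\le1$ and support in $B(\pi_{\lfloor u\rfloor},w+L)$.

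Fix a line $\gamma$. For $t\in\R$, consider the pairs consisting of a chain $(\pi_0,\dots,\pi_\ell)$ in the fiber and a coarse template $y$ for its pattern. Regard $y$ as a function on $[t,t+\ell)$, and write $\|\cdot\|_t$ for the norm on that interval. Give the pair the weight
\[
a_t(y)=\psi\big(\max_{i<\ell}\rho_{t+i}(\pi_i)\big),
\]
where $\psi$ is a fixed continuous function into $[0,1]$, equal to $1$ up to $2w+4L$ and to $0$ beyond $2w+5L$.

Some $y$ of weight $1$ satisfies $\|\xi-y\|_t\le\delta$; take $\pi_i=\gamma(t+i)$. If $a_t(y)<1$, then $\xi$ and $y$ have disjoint supports during some unit interval, so
\begin{equation}\label{eq:far}
\|\xi-y\|_t\ge\tfrac12 .
\end{equation}
Let $\cY_t$ be the set of pairs with $d(\pi_i,\gamma(\lfloor t\rfloor+i))\le2w+8L$ for all $i$. It contains all pairs of positive weight. It has at most $e^\Lambda$ elements, for some $\Lambda=O(p\ell\log\frac1\delta)$ with $1\le\Lambda\le\delta^{-4}$.

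For $0\le s\le T$ put $\beta_s=\Lambda\delta^{-2+s/T}$. Then $\beta_{s+1}=(1-\varepsilon)\beta_s$ with $\varepsilon\ge\log\frac1\delta/(2T)$. Start with $\zeta^0=\xi$. Given $\zeta^s$, let $\mu^s_t$ be the probability measure proportional to
\[
a_t(y)\exp\big(-\tfrac{\beta_s}2\|\zeta^s-y\|_t^2\big).
\]
Let $Z_t^s$ be the normalizing sum, $m_t^s$ the mean of $y$, and $v_t^s$ the mean of $\|y-m_t^s\|_t^2$. Put
\[
\zeta^{s+1}_u=\frac1\ell\int_{u-\ell}^u m^s_t(u)\,dt .
\]
Each $\zeta^s$ is a signal of width $O(L)$. We take $\xi'=\zeta^T$.

\smallskip\noindent Step 2: \emph{the energy inequality.}
Put $F_t^s=\Lambda-\log Z_t^s$, so that $F_t^0\le\frac32\Lambda$. By the Gibbs variational principle, $F^s_t$ is the minimum over probability measures $\mu$ of
\[
\tfrac{\beta_s}2\sum_y\mu(y)\|\zeta^s-y\|_t^2+\Big(\Lambda+\sum_y\mu(y)\log\frac{\mu(y)}{a_t(y)}\Big),
\]
and the minimum is attained at $\mu_t^s$. The bracket is nonnegative, so $F_t^s\ge\frac{\beta_s}2\|\zeta^s-m_t^s\|_t^2$. Using $\mu^s_t$ as a competitor at the next step gives
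\[
F_t^{s+1}\le F_t^s-\tfrac\varepsilon2\beta_sv_t^s+\tfrac{\beta_s}2\big(\|\zeta^{s+1}-m_t^s\|_t^2-\|\zeta^s-m_t^s\|_t^2\big).
\]
Since $\zeta_u^{s+1}$ is an average,
\[
\int_{u-\ell}^u\|\zeta_u^{s+1}-m_t^s(u)\|^2dt=\int_{u-\ell}^u\|\zeta_u^s-m_t^s(u)\|^2dt-\ell\|\zeta_u^{s+1}-\zeta_u^s\|^2 .
\]
Fix $t_0$ and integrate against $\chi(t)=e^{-|t-t_0|/\ell'}$. This weight varies by a factor of at most $e^{1/T}$ on an interval of length $\ell$. We obtain
\[
\int\chi F^{s+1}+\frac\varepsilon2\int\chi\,\beta_sv^s+\frac{\ell\beta_s}2\int\chi\,\|\zeta^{s+1}-\zeta^s\|^2\le e^{2/T}\int\chi F^s .
\]
So the second and third terms, summed over $s<T$, are $O(\ell'\Lambda)$.

As $\beta_s\ge\Lambda/\delta$, the bound on the third terms and Cauchy--Schwarz give
\begin{equation}\label{eq:close}
\|\zeta^s-\xi\|_t=O(T\sqrt\delta)\le\tfrac1{100}\qquad\text{for all }s,t.
\end{equation}
This proves i). The bound on the second terms gives
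\begin{equation}\label{eq:trace}
\sum_{s<T}\frac1\ell\int_{-\ell'}^{2\ell'}\beta_sv_t^s\,dt=O\Big(\frac{\ell'\Lambda}{\ell\varepsilon}\Big)=O(pT\ell').
\end{equation}

\smallskip\noindent Step 3: \emph{covering.}
Let $I_s=[-\ell'+s\ell,\,2\ell'-s\ell]$, so that $I_T=[0,\ell']$. Let $\Psi_s:L^2(I_s)\to L^2(I_{s+1})$ be given by the recipe of Step 1, with $a_t$ replaced by the indicator of $\cY_t$. This map is determined by the $(R+O(L))$-pattern of $\gamma$ on $I_0$, which we now fix.

By \eqref{eq:far} and \eqref{eq:close}, the replacement changes $\mu_t^s$ by at most $e^{\Lambda-\beta_s/10}\le e^{-1/(20\delta)}$ in total variation. Put $r_s=2^{-s}\delta^{19}$. Then
\[
\|\zeta^{s+1}-\Psi_s(\zeta^s)\|_{I_{s+1}}\le r_s/100 .
\]

The derivative of the mean with respect to $\zeta$ is $\beta_s$ times the covariance, and its trace is $\beta_s$ times the variance. Let $n_s(z)$ be $\frac1\ell$ times the integral of that trace over the windows $[t,t+\ell)\subset I_s$, computed at $z$. It bounds the trace norm of $D\Psi_s(z)$. Templates have norm at most $\sqrt\ell$, and $\beta_s\le\delta^{-6}$. Hence $\|D^2\Psi_s\|$ and $\|Dn_s\|$ are $O(T\beta_s^2\ell^{3/2})\le\delta^{-13}$. So on a ball of radius $r_s$, the map $\Psi_s$ is within $r_s/100$ of its linearization, and $n_s$ varies by less than $1$.

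The image of the unit ball under an operator of trace norm $n$ can be covered by at most $e^{24n}$ balls of radius $\frac14$. Indeed, discard the singular values $\sigma_i\le\frac18$. By comparing volumes, a $\frac18$-separated subset of the remaining ellipsoid has at most $\prod24\sigma_i$ points.

Concatenating $3T$ fine templates gives $\exp O(pT\ell')$ balls of radius $r_0$ that cover all possible $\zeta^0|_{I_0}$. To a ball with center $z$ and radius $r_s$, attach at most $e^{24n_s(z)}$ children of radius $r_{s+1}$ that cover the $r_s/100$-neighborhood of its image. In the resulting forest, the sum of $\exp(-24\sum_sn_s(z_s))$ over all branches $(z_s)$ is at most the number of roots. Each actual sequence $(\zeta^s)$ follows a branch, and by \eqref{eq:trace} that branch has $\sum_s n_s(z_s)=O(pT\ell')$. There are thus $\exp O(pT\ell')$ such branches. Their last centers are the templates of ii).
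\end{proof}

\subsection{Removing the dependence on types}

\begin{prop}\label{prop:thin}
There are an integer $T\ge\Delta^{7L^2}$ and a signal $\xi$ of width $O(L)$, with $\|\xi\|_{[t,t+1]}\ge\frac12$, having the following property. For each integer $\ell\ge T^2$, the lines in all fibers can be divided into $\exp O(T\ell L/\log L)$ classes. Two lines in one class have the same $L^2$-pattern on $[-\ell,\ell]$, and their signals are within $2^{1-T}$ on each $[i,i+1]\subset[-\ell,\ell]$, $i\in\Z$.
\end{prop}
\begin{proof}
Put $\Omega=\Delta^{7L^2}$. A $3L^2$-pattern can be extended by one step in at most $e^\Omega$ ways. We apply Lemma \ref{lem:boost} three times, starting from Lemma \ref{lem:first}. Each time $p$ grows by a constant factor, so $p=O(L/\log L)$ throughout.

The first application has $\ell'=T_1=\lceil L^{1/24}\rceil$. An $L^2$-pattern on $[0,\ell']$ is compatible with at most $\Delta^{2L\ell'}$ of the $O(L)$-patterns on $[-\ell',2\ell']$, since the extended chain lies well inside its balls. So the output is $(O(p),2^{-T_1/20},T_1,L^2)$-thin. Here the same templates serve as coarse and fine ones.

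The second application has $T_2=\lceil2^{T_1/160}\rceil$, which exceeds any fixed power of $L$, and $\ell'=T_1T_2$. Concatenate $\Omega$ windows of length $\ell'$, and allow all $e^{2\ell'\Omega}$ patterns on the two margins. The error is at most $\sqrt\Omega\,2^{-T_2}\le2^{-T_2/2}$. So the output is $(O(p),2^{-T_2/40},\Omega\ell',2L^2)$-thin.

The third application has $T=\lceil2^{T_2/320}\rceil\ge\Omega T_1T_2$ and $\ell'\le T^2$. There are now only $\exp O(T\ell')$ patterns on $[-\ell',2\ell']$. Cover $[-\ell,\ell]$ by windows of length $\ell'$, and classify each line by its patterns and by one approximating template per window.
\end{proof}

\section{Marks}\label{sec:marks}

\subsection{Probes and colors}
Let $\xi$ and $T$ be as in Proposition \ref{prop:thin}, and let $w$ be the width of $\xi$. Put
\[
R=2w+3L,\qquad \nu=\Delta^R,\qquad \ell=\lfloor2^{T/100}\rfloor,\qquad q_u(o)=\min\Big(1,\ 4\nu\int_u^{u+1}\xi_t(o)\,dt\Big).
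\]
Any fixed power of $\nu$ is smaller than $T$. The function $q_u$ has at most $\nu$ points in its support. It takes the value $1$, because $\sum_o\xi_t(o)\ge\|\xi_t\|^2$. It is $4\nu$-Lipschitz in $u$. If $|u-u'|\le1$, then points in the supports of $q_u$ and $q_{u'}$ are at distance at most $R$.

Consider the nonunit arrows $g$ lying in a word $W$ of length $R$ such that $r(g)W^i=r(g)$ for some $1\le i\le\nu$. They form a compact open set. It contains no isotropy, since $\cG$ is torsionfree. So it defines a loopless clopen graph on $X$ of degree at most $2\nu$. The greedy algorithm gives a continuous proper coloring $\kappa$ of this graph with $2\nu+1$ values.

A \emph{letter} is a word $W$ of length $R$, restricted to given values of $\kappa$ at its two ends. A letter that can be applied twice has equal values at both ends. Hence for each letter $a$,
\begin{equation}\label{eq:rigid}
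oa^i=o\text{ for some }1\le i\le\nu\quad\Longrightarrow\quad oa=o .
\end{equation}

A \emph{pointed line} is a triple $P=(\gamma,u,o)$ of a line, a time and a vertex. A \emph{probe} is a finite sequence $v$ of pairs $(t_i,a_i)$, where $|t_i|\le1$ and $a_i$ is a letter. Its \emph{duration} is $\sum t_i$, and its \emph{reach} is the largest absolute value of a partial sum. It moves $P$ step by step to
\[
Pv=\big(\gamma,\ u+\textstyle\sum t_i,\ oa_1a_2\cdots\big).
\]
Let $P[v]$ be the minimum of $q$ over the pairs of time and vertex visited, including the first. Put $P[v]=0$ if $Pv$ is undefined. Thus $P[vv']=\min(P[v],(Pv)[v'])$. Define a pseudometric on the pointed lines of all fibers by
\[
\dist(P,P')=\sup\big\{|P[v]-P'[v]|:\ v\text{ of reach at most }40\ell\big\}.
\]

Take the classes of Proposition \ref{prop:thin} on $[-50\ell,50\ell]$, and subdivide them according to the values of $\kappa$ on the balls $B(\gamma(i),3R)$. The number of classes is at most $e^H$, where
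\[
H=O(\ell\log\ell\cdot L/\log L).
\]
Let $\gamma$ and $\gamma'$ be in one class, let $|u|\le3\ell$ and $q_u(o)>0$, and let $o'$ be the copy of $o$. A probe with $P[v]>0$ stays in the support of $q$, so it can be copied too. Therefore
\begin{equation}\label{eq:class}
\dist((\gamma,u,o),(\gamma',u,o'))=O(\nu2^{-T})\le\ell^{-90}.
\end{equation}
Consequently there are pointed lines $P_1,\dots,P_m$, with $m\le\nu e^H$ and $P_j[\emptyset]=1$, such that every $P$ with $P[\emptyset]=1$ is within $\ell^{-90}$ of one of them. The indices $j$ will be our colors.

\subsection{Periods}

\begin{lem}\label{lem:gcd}
Let $\cD\subset[-6\ell,6\ell]$ be symmetric and contain $0$. There is $t_0\in[0,6\ell]$, a sum of at most $4\ell^6$ elements of $\cD$, such that each $t\ge0$ in $\cD$ is within $1/\ell$ of $it_0$ for some integer $0\le i\le\ell^3$.
\end{lem}
\begin{proof}
Put $b=\ell^3$ and $\eta=1/\ell$. Let $\cD_n$ be the set of sums of $n$ elements of $\cD$. If $\cD_{4b^2}$ meets $[\eta/4,\eta]$, take $t_0$ there.

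Otherwise, being less than $\eta/4$ apart is an equivalence relation on $\cD_{2b^2}$, and inequivalent elements are more than $\eta$ apart. At most $b$ classes meet $[-12\ell,12\ell]$. So for some $1\le n\le b$, each element of $\cD_{n+1}$ in that interval is equivalent to an element of $\cD_n$. A sum that lies in $[-6\ell,6\ell]$ can be reordered so that all its partial sums do. By induction along these partial sums, every element of $\cD_{2b^2}\cap[-6\ell,6\ell]$ is equivalent to an element of $\cD_n$.

If $\cD_n\cap(\eta,6\ell]$ is empty, take $t_0=0$. If not, take $t_0$ in this set, less than $\eta/4$ above its infimum. Given $t$, choose $i$ with $|t-it_0|\le t_0/2$. Then $t-it_0$ is equivalent to an element of $\cD_n$ whose absolute value is below the infimum, hence below $\eta/4$.
\end{proof}

Put $\varepsilon=\ell^{-40}$. A \emph{return} of color $j$ is a pair $P=(\gamma,u,o)$, $P'=(\gamma,u',o')$ on one line, both within $\varepsilon$ of $P_j$, with $|u-u'|\le6\ell$.

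\begin{lem}\label{lem:period}
For each $j$ there is a compact open bisection $U_j$ such that, in every return of color $j$, the vertices $o$ and $o'$ lie in the same $U_j$-class.
\end{lem}
\begin{proof}
Given a return, pass from $P$ to $P'$ through vertices where $q=1$. This gives a probe $v$ of reach at most $6\ell$, with $Pv=P'$ and $P[v]\ge1-\varepsilon$. Call it a \emph{return probe}. For $v'$ of reach at most $30\ell$,
\begin{equation}\label{eq:per}
P_j[vv']\ge\min(P[v],P'[v'])-\varepsilon\ge P_j[v']-2\varepsilon .
\end{equation}
Apply Lemma \ref{lem:gcd} to the set of durations of all return probes of color $j$. Let $v_0$ be a corresponding concatenation of return probes of duration $t_0$, ordered so that the partial sums of the durations lie in $[-6\ell,6\ell]$. Let $U_j$ be the product of its letters.

Take any return. By symmetry we may assume $u'\ge u$. Choose $i\le\ell^3$ with $|u'-u-it_0|\le1/\ell$. The probe $v_0^i$ consists of at most $\ell^{10}$ return probes, and its suffixes have reach at most $30\ell$. By \eqref{eq:per},
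\[
P[v_0^iv']\ge P'[v']-\ell^{-29}\qquad\text{for every }v'\text{ of reach }0.
\]
In particular $o''=oU_j^i$ is defined. Changing the time by $1/\ell$ changes $q$ by at most $4\nu/\ell$. So $P''=(\gamma,u',o'')$ satisfies $P''[v']\ge P'[v']-5\nu/\ell$ for these $v'$.

Thus $q_{u'}(o'')>0$, and $o''=o'a$ for a letter $a$. Writing $a$ also for the probe $(0,a)$, we get
\[
P'[a^{n+1}]=\min(P'[\emptyset],P''[a^n])\ge P'[a^n]-5\nu/\ell .
\]
Hence $P'[a^\nu]>0$, so the $\nu+1$ vertices $o'a^n$, $0\le n\le\nu$, lie in the support of $q_{u'}$. Two of them coincide. As $a$ acts injectively, \eqref{eq:rigid} gives $o''=o'$.
\end{proof}

\subsection{Choosing the marks}

\begin{thm}\label{thm:marks}
There are $r,\vartheta>0$, and for each line a nonempty set of \emph{marks} $(j,o)$, with the following properties.
\begin{enumerate}[i)]
\item The marks of $\gamma$ depend only on $\gamma|_{[-r,r]}$, and on the type and the values of $\kappa$ in a ball of fixed radius about $\gamma(0)$.
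\item Fix $\gamma$. Consider all lines that agree on $[-r,r]$, outside a set of measure $\vartheta$, with some translate $\gamma(\cdot+t)$, $|t|\le\ell$. Their marks have $O(\ell L/\log L)$ colors in all, and marks of the same color $j$ have their vertices in the same $U_j$-class.
\end{enumerate}
\end{thm}
\begin{proof}
Put $M=\ell^{5/4}\ge\log(4m)$ and $\theta=\ell^{-1/4}$. Define
\[
f_j(\gamma,t)=\max\Big(-2M,\ \sup_{u,o}\Big\{-\ell^{50}\dist((\gamma,u,o),P_j)-M\frac{(u-t)^2}{\ell^2}\Big\}\Big).
\]
Only times with $|u-t|\le2\ell$ matter. We have $f_j\le0$ and $\max_jf_j\ge-1$. Each $f_j$ is $4M/\ell$-Lipschitz in $t$, and $f_j+Mt^2/\ell^2$ is convex. By \eqref{eq:class}, the $f_j$ of two lines in one class differ by at most $\theta$ on $[-\ell,\ell]$.

Let $\omega_1,\dots,\omega_m$ be independent exponential variables of mean $1$. With probability at least $\frac34$, all of them are at most $M$. Put $G(t)=\max_j(\omega_j+f_j(\gamma,t))$. Call $j$ a \emph{leader} of $\gamma$ if $\omega_j+f_j(\gamma,t)\ge G(t)-\theta$ for some $|t|\le\ell$.

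If all $\omega_j\le M$, then $G+Mt^2/\ell^2$ is convex, bounded by $2M$ and $6M/\ell$-Lipschitz on $[-\ell,\ell]$. Divide this interval into $O(n)$ pieces, each of length at most $\ell/n$ and with slope variation at most $M/(\ell n)$. Linear interpolation has error at most $M/n^2$. Take $n=O(\ell^{3/4})$ and round the nodes. This shows that $G$ is uniformly within $\theta$ of a member of a fixed family of at most $e^\ell$ functions.

Fix a class, a line $\gamma_0$ in it, and a member $G_0$ of the family. Put
\[
b_j=\inf_{|t|\le\ell}\big(G_0(t)-f_j(\gamma_0,t)\big),\qquad p_j=\Pr(\omega_j>b_j+2\theta).
\]
Suppose that a line in the class has $|G-G_0|\le\theta$ and has at least $N$ leaders. Then $\omega_j\le b_j+2\theta$ for all $j$, and $\omega_j\ge b_j-3\theta$ for the leaders. The probability that $\omega_j\in[b_j-3\theta,b_j+2\theta]$ is at most $(e^{5\theta}-1)p_j\le6\theta p_j$. So our supposition has probability at most
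\[
(6\theta)^N\sum_{|I|=N}\ \prod_{j\in I}p_j\prod_{j\notin I}(1-p_j)\le\ell^{-N/5}.
\]
There are at most $e^{H+\ell}$ choices of class and $G_0$. Hence for some $N=O(\ell L/\log L)$ we can fix $\omega_j\le M$ such that no line has $N$ leaders.

Declare $(j,o)$ a mark of $\gamma$ if $j$ maximizes $\omega_j+f_j(\gamma,0)$ and $\dist((\gamma,u,o),P_j)\le\ell^{-48}$ for some $|u|\le2\ell$. A maximizer has $f_j\ge-M-1$, so marks exist. Property i) holds for large $r$.

Lines restricted to a bounded interval form a compact space in each ball, and there are finitely many types of balls. So $q$, $\dist$ and the $f_j$ are uniformly continuous in the line. If $\vartheta$ is small, each mark $(j,o)$ in ii) therefore has two properties: $j$ is a leader of $\gamma$, and $\dist((\gamma,u,o),P_j)\le\varepsilon$ for some $|u|\le3\ell$. The first bounds the number of colors. The second allows us to apply Lemma \ref{lem:period}.
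\end{proof}

\section{The transfer and the main theorems}\label{sec:transfer}

\subsection{Transfer to a space of paths}

\begin{prop}\label{prop:kill}
Let $A$ be acyclic and $C$ a contractible based complex over $B=A\rtimes\cG$. Then $\tau(C)$ maps to zero in $K_1((A\otimes\cN^{\otimes m})\rtimes\cG)$ for some $m$.
\end{prop}
\begin{proof}
Step 1: \emph{lifting to paths.}
A \emph{path of length $\lambda\ge0$} from $o'$ to $o$ is a line, of any speed and for any $S$, that equals $o'$ on $(-\infty,0)$ and $o$ on $[\lambda-1,\infty)$. Topologize paths by length and convergence in measure. Concatenation is continuous, associative and unital. It preserves speed, because of the pause at the end of each path.

Let $\mathcal E(o,o')$ be the normalized singular chains of the space of these paths, in the colimit over $S$ and the speed. The augmentation $\mathcal E(o,o')\to\Z$ is a quasi-isomorphism. Indeed, first increase $\lambda$ to at least $1$, and then slide all jumps to time $0$.

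Replacing matrix entries in $A_x$ by entries in $A_x\otimes\mathcal E(o,o')$ gives a dg ring $\tilde B$ and a surjective quasi-isomorphism $\tilde B\to B$. Lift $C$ summand by summand to a based complex $\tilde C$ over $\tilde B$. Its endomorphism complex is quasi-isomorphic to that of $C$, so it has a contraction $\tilde h$. By compactness, all paths occurring in the differential and in $\tilde h$ have speed $n$ and length at most $\lambda_0$, for some $S$, $n$ and $\lambda_0$. We fix these.

\smallskip\noindent Step 2: \emph{the transfer.}
Let $\lambda_1>0$. For a vertex $o$, consider the lines of speed $n$ that equal $o$ at negative times. Let $\mathcal X_o$ be the space of their restrictions to $[0,\lambda_1)$, metrized by the measure of the set where two of them differ.

This space is contractible, by delaying lines. It is also a compact polyhedron. For each sequence of vertices the admissible jump times form a polytope, and finitely many moments $\int_{\gamma=o'}t^i\,dt$ embed $\mathcal X_o$ as a compact semialgebraic set. Prefixing a path from $o'$ to $o$ and truncating defines a $1$-Lipschitz map $\mathcal X_o\to\mathcal X_{o'}$, compatibly with concatenation.

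Tensor each cell of $C$ at $o$ with the singular chains of $\mathcal X_o$, and let $\mathcal E$ act by the shuffle product. This gives a filtered complex $\hat C$ over $B$, contracted by $\tilde h$. By (T1) applied to the augmentation, $\tau(\hat C)=\tau(C)$.

Choose local triangulations of the $\mathcal X_o$ of small mesh. The singular chains strongly deformation retract onto the simplicial chains. By subdivision and acyclic carriers, the retraction and the homotopy can be chosen to move supports by an amount tending to $0$ with the mesh. The homological perturbation lemma then gives a based complex $C'$ with a contraction $h'$, and $\tau(C')=\tau(C)$ by (T1). A cell $y$ of $C'$ is a cell of $C$ together with a simplex. Let $\gamma_y$ be the barycenter of that simplex.

The differential of $C'$ is the simplicial boundary plus terms that lower the filtration of $C$. These terms and $h'$ are sums of composites of the operators above, and the number of factors is bounded in terms of $C$ alone. Order the cells using the face relation and the relation
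\begin{center}
``$y'$ is lower than $y$ in the filtration of $C$, and $\gamma_{y'}$ is close to $\gamma_y$ prefixed by a path of bounded length''.
\end{center}
Use the same closeness relation for the entries of $h'$. A chain in this order lowers the filtration of $C$ a bounded number of times, and its length is bounded independently of the mesh.

So we obtain a graph as in Section \ref{sec:squeeze} and a constant $\alpha$, depending only on $\tilde C$ and $\tilde h$, with the following property. If $y$ and $y'$ are adjacent, then one of $\gamma_y,\gamma_{y'}$ is within $\eta$ of the other prefixed by a path of length at most $\alpha$. For fixed $\lambda_1$, the error $\eta$ tends to $0$ with the mesh. Hence if $y$ and $y'$ are at distance at most $i$, there is $|s|\le i\alpha$ such that
\begin{equation}\label{eq:flow}
\gamma_{y'}(t)=\gamma_y(t+s)\quad\text{on }[i\alpha,\lambda_1-i\alpha],\text{ outside a set of measure }i\eta .
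\end{equation}

\smallskip\noindent Step 3: \emph{marking the cells.}
Apply Theorem \ref{thm:marks} with $L$ a multiple of $n$, and let $N=O(\ell L/\log L)$ be its bound on the number of colors. Take $L$ so large that
\[
70N\alpha n/L\le\ell .
\]
Extend each $\gamma_y$ by constants. Then $t\mapsto\gamma_y(\lambda_1/2+Lt/n)$ is a line of speed $L$. Choose locally a mark $(j(y),o(y))$ of this line.

Take $\lambda_1$ large and then the mesh small. By \eqref{eq:flow}, the lines of the cells within $70N$ of $y$ are among those considered in Theorem \ref{thm:marks} ii) for the line of $y$. So the hypotheses of Theorem \ref{thm:squeeze} hold for $C'$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
Let $A'$ be acyclic and $B=A'\rtimes\cG$. A perfect $B$-module $P$ is, up to homotopy, a summand of a based complex. Over $B[z^{\pm1}]$, let $u$ be the self-equivalence of that complex which is $z$ on $P$ and $1$ on the complement. By (T3), the torsion of its cone is $\pm[P]\cdot z$. The product with $z$ is a naturally split injection $K_0(B)\to K_1(B[z^{\pm1}])$. Apply Proposition \ref{prop:kill} to $A'[z^{\pm1}]$. It follows that $[P]$ maps to zero in $K_0((A'\otimes\cN^{\otimes m})\rtimes\cG)$ for some $m$.

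Taking $A'=A\otimes\cN^\infty\otimes\cN^{\otimes a}$ for all $a$, and using $\cN^\infty\otimes\cN^\infty\cong\cN^\infty$, we get the theorem in degree $0$.

By \cite{RSW}, every shift of the unit localizing motive is the motive of a small stable category. Tensoring such a category with $\Z$ and choosing a flat model, we obtain for each $i\in\Z$ a dg ring $\Lambda_i$ with local units such that $K_0(B\otimes\Lambda_i)\cong K_i(B)$ for all $B$. The case of degree $0$ for $A\otimes\Lambda_i$ is thus the case of degree $i$ for $A$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:low}]
Polynomial rings over $k$ are regular Noetherian and have the same $K$-theory as $k$. So $K$-regularity follows from Theorem \ref{thm:main}. The spectral sequence is that of the source of \eqref{map:ass}. It lies in the first quadrant, which gives ii). Part iii) is its exact sequence of low degree terms.
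\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Corti\~nas and Li \cite{CL} prove that the canonical correspondence from $\cG_d$ to $\cG$ induces an equivalence $\K(\fB\cG_d)\to\K(\fB\cG)$, for every independent groupoid $\cG$. The map \eqref{map:li} is natural for proper \'etale correspondences. Now apply Theorem \ref{thm:main} to both groupoids.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} P. Ara, M. Brustenga, G. Corti\~nas, \emph{$K$-theory of Leavitt path algebras}, M\"unster J. Math. 2 (2009).
\bibitem{ACM} G. Arnone, G. Corti\~nas, D. Mukherjee, \emph{Homology of Steinberg algebras}, arXiv:2412.15112.
\bibitem{BLR} A. Bartels, W. L\"uck, H. Reich, \emph{The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups}, Invent. Math. 172 (2008).
\bibitem{BY} A. Bernshteyn, J. Yu, \emph{Borel Local Lemma: arbitrary random variables and limited exponential growth}, arXiv:2412.11571.
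\bibitem{BK} A. Buss, J. Kranz, \emph{On groupoids beyond partial actions, inner amenability, and models for Kirchberg algebras}, arXiv:2604.17921.
\bibitem{CE} G. Corti\~nas, E. Ellis, \emph{Isomorphism conjectures with proper coefficients}, J. Pure Appl. Algebra 218 (2014).
\bibitem{CL} G. Corti\~nas, X. Li, \emph{Discretisation in algebraic $K$-theory of independent ample groupoids and their Steinberg algebras}, arXiv:2610.38791.
\bibitem{CT} G. Corti\~nas, A. Thom, \emph{Bivariant algebraic $K$-theory}, J. Reine Angew. Math. 610 (2007).
\bibitem{CM} M. Crainic, I. Moerdijk, \emph{A homology theory for \'etale groupoids}, J. Reine Angew. Math. 521 (2000).
\bibitem{DO} A. Douady, J. Oesterl\'e, \emph{Dimension de Hausdorff des attracteurs}, C. R. Acad. Sci. Paris 290 (1980).
\bibitem{FJ} F. T. Farrell, L. E. Jones, \emph{$K$-theory and dynamics I}, Ann. of Math. 124 (1986).
\bibitem{FW} N. J. Fine, H. S. Wilf, \emph{Uniqueness theorems for periodic functions}, Proc. Amer. Math. Soc. 16 (1965).
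\bibitem{Li} X. Li, \emph{Ample groupoids, topological full groups, algebraic $K$-theory spectra and infinite loop spaces}, Forum Math. Pi 13 (2025).
\bibitem{MPX} G. L. Miller, R. Peng, S. C. Xu, \emph{Parallel graph decompositions using random shifts}, Proc. SPAA (2013).
\bibitem{MTW} F. Muro, A. Tonks, M. Witte, \emph{On determinant functors and $K$-theory}, Publ. Mat. 59 (2015).
\bibitem{OAI} OpenAI, \emph{The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture}, preprint (2026), github.com/openai/math.
\bibitem{RTY} D. Ramras, R. Tessera, G. Yu, \emph{Finite decomposition complexity and the integral Novikov conjecture for higher algebraic $K$-theory}, J. Reine Angew. Math. 694 (2014).
\bibitem{RSW} M. Ramzi, V. Sosnilo, C. Winges, \emph{Every spectrum is the $K$-theory of a stable category}, preprint (2024).
\bibitem{Ro} K. Rose, \emph{Deterministic annealing for clustering, compression, classification, regression, and related optimization problems}, Proc. IEEE 86 (1998).
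\bibitem{Wa} F. Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. 108 (1978).
\end{thebibliography}
\end{document}
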